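\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thml}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\tOm}{\widetilde{\Omega}}
\newcommand{\tTh}{\widetilde{\Theta}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Best}{\mathsf{Best}}
\DeclareMathOperator{\tw}{tw}

\begin{document}

\title{On the query complexity of local search in graphs: structure and algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In the local search problem, we are given a graph $G$ and oracle access to a function on its vertices, and we must find a local minimum with few queries. The deterministic complexity of this problem is governed by the separators of $G$. Its randomized and quantum complexities were known for special families, such as hypercubes and grids, while for general graphs the bounds were polynomially far apart.

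We determine both complexities, up to polylogarithmic factors, for \emph{every} graph of bounded degree. Let $s_q(G)$ be the variant of the separation number in which a balanced partition is measured by the $\ell_q$-norm of the boundary sizes of its parts. Then the randomized complexity is $\tTh(s_2(G))$ and the quantum complexity is $\tTh(\sqrt{s_{3/2}(G)})$. Equivalently, they are the side lengths of the largest two-dimensional and the largest three-dimensional grid, respectively, that $G$ contains as a minor with polylogarithmic congestion. The lower bounds hold for unimodal functions, so the same formulas give the complexity of minimizing $G^p$-unimodal functions. We deduce that on all graphs, of any degree, the deterministic complexity is at most the square of the randomized one and the cube of the quantum one, up to polylogarithmic factors. Both exponents are optimal.
\end{abstract}

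\maketitle

\section{Introduction}

\subsection{Avant-propos.}
A function on the vertices of a graph $G$ is \emph{unimodal} if each of its local minima is global, and \emph{$G^p$-unimodal} if it is unimodal on the $p$th power of $G$. To minimize such a function, it is enough to find a local minimum. When evaluating the function is expensive, the natural cost of doing so is the number of evaluations.

The center problem is a good example, since evaluating a radius function takes a breadth-first search. Chalopin, Chepoi, Dragan, Ducoffe, and Vax\`es \cite{CCDDV} proved that the radius functions of several central classes of metric graph theory are $G^2$-unimodal, and they minimized them by two methods. \emph{Sample-select-descent} evaluates about $\sqrt n$ random vertices and descends from the best one. It applies to every graph, but it is wasteful on trees. \emph{Cut-on-best-neighbor} repeatedly discards half of the graph. It is much faster, but it relies on good cuts. They proposed to study general $G^p$-unimodal functions, in connection with a question of Br\^anzei, Choo, and Recker \cite{BCR}: in what way is the complexity of local search determined by the geometry of the underlying graph?

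In this paper, we answer this question for all graphs of bounded degree, for both randomized and quantum algorithms. The optimal algorithm combines sampling and cutting: it partitions the graph and then samples \emph{parts} instead of vertices. The only obstruction to a good partition is a large grid.

\subsection{Related work.}
Let $G$ have $n$ vertices, maximum degree $\Delta$, and treewidth $\tw(G)$. Denote by $D(G)$, $R(G)$, and $Q(G)$ the deterministic, randomized, and quantum query complexities of local search on $G$. The notations $\tO,\tOm,\tTh$ hide factors polylogarithmic in $n$.

The deterministic case goes back to Llewellyn, Tovey, and Trick \cite{LTT}. Their separator arguments give $D(G)=\tTh(\tw(G)+\Delta)$; see also \cite{SS}. Aldous \cite{Al} introduced the sampling method, which gives $R(G)=\cO(\sqrt{n\Delta})$, and showed that it is nearly optimal on hypercubes. Aaronson \cite{Aa} proved $Q(G)=\cO(n^{1/3}\Delta^{1/6})$ and introduced the relational adversary method for lower bounds. Verhoeven \cite{Ve} gave a quantum version of the separator algorithm. Zhang \cite{Zh} obtained tight bounds for hypercubes and high-dimensional grids, and Sun and Yao \cite{SY} obtained nearly tight bounds in low dimension. Dinh and Russell \cite{DR} gave lower bounds for vertex-transitive graphs.

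For general graphs, Santha and Szegedy \cite{SS} proved $Q(G)=\tOm((\tw(G)/\Delta)^{1/8})$ and deduced that $D$, $R$, and $Q$ are polynomially related. Br\^anzei, Choo, and Recker \cite{BCR} proved $R(G)=\tOm((\tw(G)/\Delta)^{1/4})$. They also gave a lower bound in terms of vertex congestion, which yields $R(G)=\tTh(\sqrt n)$ for bounded-degree expanders. Spectral lower bounds appear in \cite{BR}. To our knowledge, no parameter was known to determine $R(G)$ or $Q(G)$ within a subpolynomial factor, even for graphs of maximum degree three.

\subsection{Our results.}
For $C\subseteq U\subseteq V(G)$, let $e_U(C)$ be the number of edges between $C$ and $U\setminus C$. A partition of $U$ is \emph{balanced} if each part has at most $|U|/2$ vertices. For $q\ge1$, define the \emph{$\ell_q$-separation number} of $G$ by
\[
s_q(G)=\max_{U\subseteq V(G),\ |U|\ge 2}\ \ \min_{\cP}\ \Big(\sum_{C\in\cP}e_U(C)^q\Big)^{1/q},
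\]
where $\cP$ ranges over the balanced partitions of $U$. The number of parts is not restricted. Our main result is the following.

\begin{thml}\label{A} (Propositions \ref{upper} and \ref{lower})
For every connected graph $G$ with $n\ge2$ vertices and maximum degree $\Delta$,
\[
\Omega\Big(\frac{s_2(G)}{\Delta^2\log^5 n}\Big)\le R(G)\le \cO\big(s_2(G)\log n\big),
\]
\[
\Omega\Big(\frac{\sqrt{s_{3/2}(G)}}{\Delta^{3/2}\log^5 n}\Big)\le Q(G)\le \cO\Big(\sqrt{s_{3/2}(G)}\,\log^2 n\Big).
\]
The lower bounds hold even for functions with a unique local minimum.
\end{thml}

The bounds match up to polylogarithmic factors whenever $\Delta$ is bounded or polylogarithmic. For such graphs, a nearly optimal strategy can be computed from $G$ in polynomial time (Remark \ref{poly}). For bounded $\Delta$ and $p$, the same bounds hold for minimizing $G^p$-unimodal functions (Corollary \ref{powers}).

The second result describes the obstructions. A \emph{model} of a graph $F$ in $G$ is a family of nonempty connected sets $B_x\subseteq V(G)$, $x\in V(F)$, such that $B_x\cap B_y\ne\varnothing$ for every edge $xy$ of $F$. It has \emph{congestion} $c$ if each vertex of $G$ belongs to at most $c$ of these sets. Let $[g]^d$ be the $d$-dimensional grid with side $g$, and set
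\[
\gamma_d(G)=\max\{g/c:\ [g]^d\text{ has a model of congestion $c$ in $G$}\}.
\]

\begin{thml}\label{B} (Theorem \ref{grids})
Every connected graph satisfies $R(G)=\tOm(\gamma_2(G))$ and $Q(G)=\tOm(\gamma_3(G))$. If $\Delta$ is polylogarithmic, then $R(G)=\tTh(\gamma_2(G))$ and $Q(G)=\tTh(\gamma_3(G))$.
\end{thml}

Our last result needs no assumption on the degrees. It gives the optimal form of the polynomial relation of \cite{SS}.

\begin{thml}\label{C} (Theorem \ref{all})
Every connected graph satisfies $R(G)=\tOm(\tw(G)^{1/2}+\Delta)$ and $Q(G)=\tOm(\tw(G)^{1/3}+\Delta^{1/2})$. Consequently,
\[
D(G)=\tO(R(G)^2)\qquad\text{and}\qquad D(G)=\tO(Q(G)^3).
\]
Both exponents are optimal.
\end{thml}

For graphs of polynomially large degree, Theorem \ref{A} leaves a polynomial gap, and we do not obtain a characterization.

\subsection{Expanders, minor-free graphs, and subdivisions.}
The partition into singletons gives $s_q(G)\le\Delta n^{1/q}$, which corresponds to the algorithms of Aldous and Aaronson. Theorem \ref{A} shows that little expansion is needed to make these algorithms nearly optimal. In bounded degree, an isoperimetric inequality of dimension two forces $R(G)=\tTh(\sqrt n)$, and one of dimension three forces $Q(G)=\tTh(n^{1/3})$. In particular, the latter holds for all bounded-degree expanders (Corollary \ref{iso}). At the other extreme, randomization gains at most a polylogarithmic factor on graphs excluding a fixed minor (Corollary \ref{minor}).

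In general, both classical methods can be far from optimal. Take a cubic expander with $k$ vertices and subdivide each edge $k$ times. Then $\sqrt n$ and $\tw(G)$ are both of order $k$, so sampling vertices and querying separators both cost about $k$. Cutting every long path once splits $G$ into $k$ trees with three outgoing edges each. If one tree holds more than half of a given set $U$, split it further at a centroid. This shows that $s_2(G)=\cO(\sqrt k)$, so $\tO(\sqrt k)$ queries suffice.

\subsection{The structure of the paper.}
Section \ref{prelim} contains definitions and the results that we use from the literature, and Section \ref{overview} outlines the proofs. The algorithm is presented in Section \ref{algo}. Section \ref{ruler} proves lower bounds for two specific families of graphs, and Section \ref{models} transfers them to arbitrary graphs. Theorems \ref{B} and \ref{C} and the corollaries are proved in Section \ref{conseq}. Section \ref{persp} lists open questions.

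\section{Preliminaries}\label{prelim}

\subsection{Graphs.}
The graph $G=(V,E)$ is finite, simple, and connected, with $n\ge2$ vertices. For $U\subseteq V$, let $N(U)$ be the set of vertices outside $U$ with a neighbor in $U$, and write $e(U)=e_V(U)$. The \emph{$q$-norm} of a partition $\cP$ of $U$ is $(\sum_{C\in\cP}e_U(C)^q)^{1/q}$.

If $F$ is a minor of $G$ with maximum degree $\Delta_F$, then $F$ has a model of congestion $\Delta_F+1$ in $G$. Indeed, it suffices to add to each branch set one adjacent vertex from each branch set that corresponds to a neighbor in $F$.

\begin{lemma}\label{norms}
We have $s_2\le s_{3/2}$, $\ s_1\le s_{3/2}^{3/2}\le s_2^2$, and $\tw(G)\le s_1(G)\log_2n$.
\end{lemma}

\begin{proof}
The first two assertions hold for the norms of any vector of nonnegative integers. For the third, every $U$ with $|U|\ge2$ has a balanced partition with at most $s_1/2$ edges between distinct parts. Delete one end of each such edge and recurse on the parts. This gives a tree decomposition of width at most $(s_1/2)\log_2n$.
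\end{proof}

\subsection{Local search.}
The algorithm knows $G$ and a finite linearly ordered set $\Lambda$, and it has oracle access to a function $f:V\to\Lambda$. It must return a vertex $v$ with $f(v)\le f(y)$ for all neighbors $y$ of $v$. Randomized and quantum algorithms must succeed with probability at least $9/10$. The numbers $D(G),R(G),Q(G)$ are the optimal worst-case numbers of queries, maximized over $\Lambda$. All three are at least $1$.

The minimum of $f$ on a set of $N$ vertices can be found with $N$ classical queries. It can also be found with $\cO(\sqrt N\log(1/\varepsilon))$ quantum queries and error probability $\varepsilon$ \cite{DH}. The separator algorithm of \cite{LTT} consists of $\cO(\log n)$ such minimizations, each on a balanced separator or on the neighborhood of a vertex. Hence (see also \cite{Ve})
\begin{equation}\label{sepalg}
D(G)=\tO(\tw(G)+\Delta)\qquad\text{and}\qquad Q(G)=\tO\big(\sqrt{\tw(G)+\Delta}\big).
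\end{equation}

We will use the weighted adversary bound in the following form.

\begin{theorem}[Ambainis \cite{Am}]\label{amb}
Let $\mathcal X,\mathcal Y$ be disjoint nonempty sets of functions on a common finite domain. Call two functions \emph{opposite} if one is in $\mathcal X$ and the other in $\mathcal Y$. For opposite $f,f'$, let $\omega(f,f')=\omega(f',f)>0$. Whenever $f(v)\neq f'(v)$, let $\omega'(f,f',v)$ be positive numbers with $\omega'(f,f',v)\,\omega'(f',f,v)\ge\omega(f,f')^2$. Suppose that for all $f\in\mathcal X\cup\mathcal Y$ and all $v$,
\[
\sum_{f':\,f'(v)\ne f(v)}\omega'(f,f',v)\le\eta\sum_{f'}\omega(f,f'),
\]
where $f'$ ranges over the functions opposite to $f$. Then distinguishing $\mathcal X$ from $\mathcal Y$ requires $\Omega(1/\eta)$ quantum queries.
\end{theorem}

\subsection{Hierarchies.}
A \emph{hierarchy} of $G$ is a rooted tree $\cT$ whose nodes are subsets of $V$. The root is $V$, the leaves are singletons, and the children of each inner node partition it.

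\begin{theorem}[R\"acke \cite{Ra}; Harrelson, Hildrum, and Rao \cite{HHR}]\label{racke}
Every connected graph has a hierarchy $\cT$ of height $\cO(\log n)$, computable in polynomial time, with the following property. Let $\lambda\ge1$, and consider a multiset of pairs of vertices such that, for every $C\in\cT$, at most $\lambda e(C)$ pairs have exactly one end in $C$. Then one can simultaneously send a unit of flow between the ends of every pair, with total flow $\cO(\lambda\log^3n)$ on each edge.
\end{theorem}

The flows can be replaced by single paths with the same bound. To see this, choose a path for each pair independently according to its flow, and apply Chernoff's inequality to each edge \cite{RT}.

\section{Technical overview}\label{overview}

\subsection{Sampling parts.}
Fix a balanced partition, and let $e_C$ be the number of edges leaving the part $C$. After querying the ends of these edges, we either know that $C$ contains a local minimum or leave $C$ for good. So $C$ behaves like a single vertex of cost $e_C$. If each part is sampled with probability $e_C/s$, then sampling costs $\sum e_C^2/s$ in expectation, and the descent that follows costs $\cO(s)$. These costs balance when $s$ is the $\ell_2$-norm of $(e_C)$. With quantum minimum finding, the same computation leads to the $\ell_{3/2}$-norm.

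\subsection{Why grids appear.}
Let $q=d/(d-1)$, so that $q=2$ corresponds to $d=2$ and $q=3/2$ to $d=3$. A compact piece of the $d$-dimensional grid with $\ell$ vertices has about $\ell^{1/q}$ outgoing edges. Hence a set with $e$ outgoing edges has room for about $e^q$ grid vertices. On a hierarchy, the number of grid vertices that fit is given by a simple recursion, and the same recursion computes a partition of smallest $q$-norm. Theorem \ref{racke} then supplies the paths that realize the grid edges. Placing a recursively separable network on the leaves of a tree is an idea from the theory of fat-trees \cite{Le}.

\subsection{Hard instances.}
As in \cite{Al,Aa,Zh}, the hard functions hide a long descending path, and as in \cite{Zh}, one coordinate serves as a clock. In low dimension, the path must be hard to predict at all time scales; compare \cite{BPP,BM,SY}. Our embedding applies to any graph that decomposes as a grid does. We can therefore choose the graph so that a very simple random path has this property.

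\section{The sample-select-cut algorithm}\label{algo}

Set $\theta=1$ in the randomized case and $\theta=1/2$ in the quantum case, and let $q=1+\theta$. Let $s\ge1$ be such that every $U$ with $|U|\ge2$ has a balanced partition of $q$-norm at most $s$.

The procedure $\Best(X,u)$ returns a vertex minimizing $f$ on $X\cup\{u\}$, and it returns $u$ whenever $u$ is such a vertex. We define its \emph{cost} as $(|X|+1)^\theta$. The algorithm starts with $U=V$ and an arbitrary vertex $u$. While $|U|\ge2$, it performs the following \emph{round}.
\begin{enumerate}[(1)]
\item Take a balanced partition $\cP$ of $U$ of $q$-norm at most $s$. For $C\in\cP$, write $e_C=e_U(C)$, and let $Z_C$ be the set of all ends of the edges between $C$ and $U\setminus C$.
\item (Sample) Choose each $C\in\cP$ independently with probability $p_C=(e_C/s)^\theta\le1$. Let $X$ be the union of the sets $Z_C$ over the chosen parts.
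\item (Select) Set $u\leftarrow\Best(X,u)$.
\item (Descent) Let $C$ be the part containing $u$, and set $u\leftarrow\Best(Z_C,u)$. If now $u\notin C$, repeat this step.
\item (Cut) Set $U\leftarrow C$.
\end{enumerate}
When $|U|=1$, the algorithm returns $u$.

\begin{lemma}\label{correct}
The algorithm returns a local minimum after at most $\log_2n$ rounds.
\end{lemma}

\begin{proof}
The value $f(u)$ never increases, and it strictly decreases before each repetition of Step (4). So each round ends, and it at least halves $|U|$.

We claim that between rounds, $u\in U$ and $f(u)\le f(y)$ for all $y\in N(U)$. This is true at the start. During a round, $u$ stays in $U$ because $Z_C\subseteq U$. At the end of Step (4), $u\in C$ and $f(u)\le f(y)$ for all $y\in Z_C$. Since $N(C)\subseteq Z_C\cup N(U)$, the claim is preserved. For $U=\{u\}$, it says that $u$ is a local minimum.
\end{proof}

\begin{lemma}\label{cost}
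The expected total cost of the calls to $\Best$ in a round is $\cO(s^\theta)$.
\end{lemma}

\begin{proof}
Since $|Z_C|\le2e_C$, we have $\mathbb E|X|\le2\sum_Ce_C^{1+\theta}/s^\theta\le2s$. By concavity, Step (3) has expected cost $\cO(s^\theta)$.

For a part with $e_C\ge1$, let $m_C$ be the minimum of $f$ on $Z_C$. Call such a part \emph{alive} if $m_C<f(u)$ just after Step (3). List the parts with $e_C\geq 1$ as $C_1,C_2,\dots$ by nondecreasing $m_C$. If $C_i$ is alive, then none of $C_1,\dots,C_i$ was chosen in Step (2). Therefore
\begin{equation}\label{alive}
\mathbb E\sum_{C\text{ alive}}e_C^\theta\ \le\ s^\theta\sum_ip_{C_i}\prod_{j<i}(1-p_{C_j})\ \le\ s^\theta ,
\end{equation}
because the last sum is the probability that some part is chosen.

Suppose that Step (4) moves $u$ from a part $C$ to a vertex $y$ of another part $C'$. Then $y$ is an end of an edge between $C$ and $C'$, so $y\in Z_{C'}$. Moreover, $f(y)$ is smaller than all previous values of $f(u)$. Thus $C'$ is alive. It has not been treated earlier in Step (4), since otherwise we would already have $f(u)\le m_{C'}\le f(y)$ before the move.

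Consequently, Step (4) treats one initial part, at cost $\cO(s^\theta)$, and then distinct alive parts $C'$, each at cost at most $3e_{C'}^\theta$. The lemma follows from \eqref{alive}.
\end{proof}

\begin{proposition}\label{upper}
$R(G)=\cO(s_2(G)\log n)$ and $Q(G)=\cO(\sqrt{s_{3/2}(G)}\log^2n)$.
\end{proposition}

\begin{proof}
Take $s=s_q(G)$. By Lemmas \ref{correct} and \ref{cost}, the expected total cost is $\cO(s^\theta\log n)$. Stop the algorithm if the cost exceeds $20$ times this bound, which happens with probability at most $1/20$.

In the randomized case, the number of queries is at most the cost. In the quantum case, note that a round makes at most $|U|+1$ calls to $\Best$, so there are at most $3n$ calls in all. We run each of them with error probability $1/(60n)$, using $\cO(\log n)$ queries per unit of cost.
\end{proof}

\section{Local search in ruler graphs}\label{ruler}

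From now on, $d\in\{2,3\}$ and $q=d/(d-1)$.

\subsection{Ruler graphs.}
Let $b=2^{d-1}$, $\Sigma=\{0,\dots,b-1\}$, $k\ge1$, and $L=2^k-1$. For $t\ge1$, let $\nu(t)$ be the exponent of the largest power of $2$ dividing $t$. The \emph{ruler graph} $H_{d,k}$ has as vertices the pairs $(t,y)$ with $0\le t\le L$ and $y\in\Sigma^k$. The digits of $y$ are numbered $0,\dots,k-1$. The edges join $(t-1,y)$ to $(t,y')$ whenever $y$ and $y'$ agree in all digits except possibly digit $\nu(t)$.

This graph has $2^{dk}$ vertices and maximum degree at most $2b$. It is connected, since each row $\{(t,y):0\le t\le L\}$ is a path and digit $i$ can be changed at time $2^i$.

A word $\xi\in\Sigma^L$ defines a path $(t,y_t)_{0\le t\le L}$ as follows. We set $y_0=(0,\dots,0)$, and we obtain $y_t$ from $y_{t-1}$ by overwriting digit $\nu(t)$ with $\xi_t$. We say that $\xi$ \emph{hits} the vertices of this path and \emph{misses} the others. Define
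\[
f_\xi(t,y)=\begin{cases}-t&\text{if $\xi$ hits $(t,y)$,}\\ \text{the distance from $(t,y)$ to $(0,y_0)$}&\text{otherwise.}\end{cases}
\]
Distinct words give distinct functions. A missed vertex has a positive value, and any neighbor closer to $(0,y_0)$ has a smaller value. A hit vertex with $t<L$ has a smaller successor on the path. Hence $(L,y_L)$ is the unique local minimum of $f_\xi$. Since $L$ is odd, digit $0$ of $y_L$ is $\xi_L$. Finding the local minimum therefore reveals $\xi_L$.

\subsection{Weights.}
Call two words \emph{opposite} if their last letters have different parities. For opposite words, let $r(\xi,\xi')\le L-1$ be the length of their longest common prefix, and set
\[
\omega(\xi,\xi')=b^{-(L-r(\xi,\xi'))}.
\]
If $r(\xi,\xi')=r$, this is the probability that a uniformly random completion of $\xi_1\cdots\xi_r$ equals $\xi'$. For a fixed $\xi$, the opposite words with $r(\xi,\xi')=r$ have total weight $\frac12(1-\frac1b)$ if $r<L-1$, and $\frac12$ if $r=L-1$. Thus $W=\sum_{\xi'}\omega(\xi,\xi')$ does not depend on $\xi$, and $W\ge L/4$.

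A vertex $v=(t,y)$ \emph{separates} $\xi$ and $\xi'$ if $f_\xi(v)\ne f_{\xi'}(v)$. This means that exactly one of the two words hits $v$, and it implies $r(\xi,\xi')<t$. For $1\le\tau\le t$, let $\omega_\tau(\xi,v)$ be the total weight of the words $\xi'$ that are opposite to $\xi$, are separated from it by $v$, and satisfy $r(\xi,\xi')=t-\tau$.

\begin{lemma}\label{unpred}
We always have $\omega_\tau(\xi,v)\le1$. If $\xi$ misses $v$, then $\omega_\tau(\xi,v)\le b/\tau^{d-1}$.
\end{lemma}

\begin{proof}
The quantity $\omega_\tau(\xi,v)$ is a probability, which proves the first bound. If $\xi$ misses $v=(t,y)$, it is at most the probability that a random completion $\xi'$ of $\xi_1\cdots\xi_{t-\tau}$ hits $v$.

Let $j=\lfloor\log_2\tau\rfloor$. On the $\tau\ge2^j$ consecutive integers $t-\tau+1,\dots,t$, the function $\nu$ takes each of the values $0,\dots,j-1$. So the digits $0,\dots,j-1$ of the position of $\xi'$ at time $t$ are copies of $j$ different random letters. The probability of hitting $v$ is therefore at most $b^{-j}\le(2/\tau)^{d-1}=b/\tau^{d-1}$.
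\end{proof}

\subsection{The lower bounds.}

\begin{proposition}\label{hard}
$R(H_{2,k})=\Omega(2^k/k)$ and $Q(H_{3,k})=\Omega(2^k/k)$, even for functions with a unique local minimum.
\end{proposition}

\begin{proof}
First let $d=2$. We use the relational argument of Aaronson \cite{Aa}. Suppose that a randomized algorithm makes $T$ queries. Fixing its random choices gives a deterministic algorithm that is correct for at least $9/10$ of the $b^L$ words. The ordered pairs of opposite words have total weight $b^LW$, and each word has weight $W$. So the pairs on which the algorithm is correct for both words have weight at least $\frac45b^LW$.

For each such pair, the two outputs differ. Hence both runs query a common vertex $v$ that separates the two words. Charge the pair to the word that misses $v$, and to the query $v$ in its run. By Lemma \ref{unpred}, and counting both orders of each pair, a query receives weight at most $2\sum_{\tau\le L}2/\tau=\cO(k)$. Thus $\frac45b^LW\le b^L\,T\cdot\cO(k)$, which gives $T=\Omega(L/k)$.

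Now let $d=3$. We apply Theorem \ref{amb} to the functions $f_\xi$, divided according to the parity of $\xi_L$. If $v=(t,y)$ separates opposite words $\xi,\xi'$, let $\tau=t-r(\xi,\xi')$ and set
\[
\omega'(\xi,\xi',v)=\begin{cases}\omega(\xi,\xi')\cdot\tau&\text{if $\xi$ misses $v$,}\\ \omega(\xi,\xi')/\tau&\text{if $\xi$ hits $v$.}\end{cases}
\]
Exactly one of the words hits $v$, so $\omega'(\xi,\xi',v)\,\omega'(\xi',\xi,v)=\omega(\xi,\xi')^2$. By Lemma \ref{unpred}, the sum of $\omega'(\xi,\xi',v)$ over $\xi'$ is at most $\sum_{\tau\le L}\tau\cdot4/\tau^2$ if $\xi$ misses $v$, and at most $\sum_{\tau\le L}1/\tau$ if $\xi$ hits $v$. Both sums are $\cO(k)$. Since $W\ge L/4$, the theorem applies with $\eta=\cO(k/L)$.
\end{proof}

\section{Models and separation numbers}\label{models}

\subsection{Transferring lower bounds.}
The sets of a model may overlap, so a descending path lifted from $F$ to $G$ may cross itself. Taking a pointwise minimum resolves these crossings.

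\begin{lemma}\label{mono}
If a graph $F$ of maximum degree $\Delta_F$ has a model of congestion $c$ in $G$, then
\[
R(F)=\cO\big(c(\Delta_F+1)R(G)\big)\qquad\text{and}\qquad Q(F)=\cO\big(c(\Delta_F+1)Q(G)\big).
\]
The same holds for the problems restricted to functions with a unique local minimum.
\end{lemma}

\begin{proof}
Fix a vertex $z_x\in B_x$ for each vertex $x$ of $F$, and a vertex $z_{xy}\in B_x\cap B_y$ for each edge $xy$. Let $f$ be a function on $F$. If $x$ is a local minimum of $f$, set $t_x=z_x$. Otherwise, let $y$ be the first neighbor of $x$, in some fixed order, with $f(y)<f(x)$, and set $t_x=z_{xy}$.

Let $d_x$ be the distance in the subgraph induced by $B_x$. For a vertex $v$ of $B=\bigcup_xB_x$, define
\[
\tilde f(v)=\min_{x:\,v\in B_x}\big(f(x),\,d_x(v,t_x)\big),
\]
where pairs are ordered lexicographically. For $v\notin B$, set $\tilde f(v)=(\infty,d_G(v,B))$. One value of $\tilde f$ can be computed with $c(\Delta_F+1)$ queries to $f$. In the quantum case, twice as many queries suffice, since we must uncompute.

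Let $v$ be a local minimum of $\tilde f$. Then $v\in B$, since any other vertex has a smaller neighbor in the direction of $B$. Let $x$ attain the minimum defining $\tilde f(v)$. If $v\ne t_x$, then a neighbor of $v$ in $B_x$ that is closer to $t_x$ has a smaller value. Hence $v=t_x$. If $x$ were not a local minimum of $f$, then $t_x$ would lie in a set $B_y$ with $f(y)<f(x)$, contrary to the choice of $x$. So $x$ is a local minimum of $f$, and one more evaluation of $\tilde f$ finds it.

Finally, if $x$ is the only local minimum of $f$, the same argument shows that $z_x$ is the only local minimum of $\tilde f$.
\end{proof}

\subsection{Nested graphs.}
Let $F$ be a graph on the vertex set $\{0,\dots,2^{dk}-1\}$. For $0\le j\le k$, a \emph{block of level $j$} is a set of vertices of the form $\{i2^{dj},\dots,(i+1)2^{dj}-1\}$. We call $F$ \emph{nested of order $k$} if at most $2^d\cdot2^{(d-1)j}$ edges leave each block of level $j$.

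\begin{lemma}\label{nested}
With suitable numberings, the grid $[2^k]^d$ and the ruler graph $H_{d,k}$ are nested of order $k$. In any nested graph, at most $2^{2d+2}\ell^{1/q}$ edges leave an interval of $\ell$ consecutive vertices.
\end{lemma}

\begin{proof}
In the grid, take the dyadic cubes of side $2^j$ as the blocks of level $j$. At most $2d\cdot2^{(d-1)j}$ edges leave such a cube, and $2d\le2^d$.

In $H_{d,k}$, a block of level $j$ is obtained by restricting $t$ to an interval $[i2^j,(i+1)2^j)$ and fixing the digits $j,\dots,k-1$ of $y$. If $t-1$ and $t$ both belong to this interval, then $\nu(t)<j$. So an edge can leave the block only backward from its first layer or forward from its last layer. There are at most $2b\cdot b^j=2^d\cdot2^{(d-1)j}$ such edges.

In both graphs, a block of level $j+1$ is the disjoint union of $2^d$ blocks of level $j$. We number the vertices recursively according to these decompositions.

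An interval of length $\ell$ is the disjoint union of the maximal blocks that it contains. There are at most $2^{d+1}$ of these on each level, and their levels satisfy $2^{dj}\le\ell$. Summing the geometric series gives at most $2^{d+1}\cdot2^d\cdot2\ell^{(d-1)/d}$ outgoing edges.
\end{proof}

\subsection{The capacity of a hierarchy.}
Let $\cT$ be the hierarchy of Theorem \ref{racke}, and let $h=\cO(\log n)$ be its height. For a leaf $C$, set $a(C)=\lceil e(C)^q\rceil$. For an inner node $C$, set
\[
A(C)=\sum_{C'\text{ child of }C}a(C'),\qquad a(C)=\min\big\{\lceil e(C)^q\rceil,\ A(C)\big\}.
\]
The \emph{capacity} $A^*$ of $\cT$ is the maximum of $A(C)$ over the inner nodes. Note that $1\le A^*\le n^3$. The next two lemmas show that the capacity bounds the norms of partitions from above and the sizes of models from below.

\begin{lemma}\label{partition}
Every $U\subseteq V$ with $|U|\ge2$ has a balanced partition of $q$-norm at most $(hA^*)^{1/q}$.
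\end{lemma}

\begin{proof}
By induction from the leaves, every node $C$ can be partitioned into nodes $C_i$ with $\sum_ie(C_i)^q\le a(C)$. Indeed, we either keep $C$ whole or combine the partitions of its children.

Call a node \emph{big} if it contains more than half of $U$. The big nodes form a path starting at the root, and none of them is a leaf, so there are at most $h$ of them. Their children that are not big form a partition of $V$. Partition each of these children as above. This gives a partition of $V$ into nodes $C_i$, none of them big, with
\[
\sum_ie(C_i)^q\le\sum_{C\text{ big}}A(C)\le hA^*.
\]
The nonempty sets $C_i\cap U$ form a balanced partition of $U$, and $e_U(C_i\cap U)\le e(C_i)$.
\end{proof}

\begin{lemma}\label{embed}
If $2^{dk}\le A^*$, then every nested graph $F$ of order $k$ has a model in $G$ of congestion $\cO(\Delta^q\log^3n)$.
\end{lemma}

\begin{proof}
Choose a node $C_0$ with $A(C_0)=A^*$. We assign to $C_0$ and to each of its descendants $C$ an interval $I(C)$ of vertices of $F$, possibly empty. Start with $I(C_0)=V(F)$. If $C$ is an inner node with $|I(C)|\le A(C)$, split $I(C)$ into consecutive intervals $I(C')$, one for each child $C'$, with $|I(C')|\le a(C')$. The process can continue, because $a(C')\le A(C')$ for inner nodes.

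Define $\varphi:V(F)\to V$ by $\varphi(x)=v$ if $x\in I(\{v\})$. Each vertex of $G$ has at most $\lceil\Delta^q\rceil$ preimages.

Consider the pairs $\{\varphi(x),\varphi(y)\}$, where $xy$ runs over the edges of $F$. If $C$ is a proper descendant of $C_0$, then $\varphi^{-1}(C)=I(C)$ has length at most $\lceil e(C)^q\rceil\le(2e(C))^q$. By Lemma \ref{nested}, at most $2^{2d+3}e(C)$ pairs have exactly one end in $C$. Any other node contains $C_0$ or is disjoint from it, so no pair has exactly one end in it.

By Theorem \ref{racke} and the remark following it, there are paths $P_{xy}$ from $\varphi(x)$ to $\varphi(y)$ such that each edge of $G$ lies on $\cO(\log^3n)$ of them. If $\varphi(x)=\varphi(y)$, we take the one-vertex path. Let $B_x$ consist of $\varphi(x)$ and the vertices of all paths $P_{xy}$ with $y$ adjacent to $x$. These sets form a model of $F$.

A vertex $v$ belongs to $B_x$ only if $\varphi(x)=v$ or some path $P_{xy}$ uses an edge at $v$. The congestion is therefore at most $\lceil\Delta^q\rceil+\cO(\Delta\log^3n)$.
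\end{proof}

We can now complete the proof of Theorem \ref{A}.

\begin{proposition}\label{lower}
We have $R(G)=\Omega\big(s_2(G)/(\Delta^2\log^5n)\big)$ and $Q(G)=\Omega\big(\sqrt{s_{3/2}(G)}/(\Delta^{3/2}\log^5n)\big)$, even for functions with a unique local minimum.
\end{proposition}

\begin{proof}
Take $d=2$ for $R$ and $d=3$ for $Q$. Let $k$ be the largest integer with $2^{dk}\le A^*$, so that $k=\cO(\log n)$. Lemma \ref{partition} gives $s_q(G)^q\le hA^*$. Since $q/d=1/(d-1)$,
\begin{equation}\label{side}
2^k\ \ge\ \tfrac12(A^*)^{1/d}\ =\ \Omega\big(s_q(G)^{1/(d-1)}/\log n\big).
\end{equation}
If $k=0$, the claimed bound is trivial. Otherwise, by Lemmas \ref{nested} and \ref{embed}, the ruler graph $H_{d,k}$ has a model of congestion $c=\cO(\Delta^q\log^3n)$ in $G$. Its degree is at most $8$. Lemma \ref{mono} and Proposition \ref{hard} now give the lower bound $\Omega(2^k/(ck))$, and we conclude by \eqref{side}.
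\end{proof}

\begin{remark}\label{poly}
The hierarchy, its capacity, and the partitions of Lemma \ref{partition} are computable in polynomial time. With these partitions, the algorithm of Section \ref{algo} makes $\tO((A^*)^{1/d})$ queries. The proof above shows that $\tOm((A^*)^{1/d}/\Delta^q)$ queries are necessary. So for polylogarithmic $\Delta$, the complexities $R(G)$ and $Q(G)$ can be approximated within a polylogarithmic factor in polynomial time, together with strategies achieving them.
\end{remark}

\section{Consequences}\label{conseq}

\subsection{Isoperimetry and grids.}

\begin{corollary}\label{iso}
Let $\Delta$ and $\alpha>0$ be fixed. If $e(C)\ge\alpha|C|^{1/2}$ whenever $|C|\le n/2$, then $R(G)=\tTh(n^{1/2})$. If $e(C)\ge\alpha|C|^{2/3}$ whenever $|C|\le n/2$, then $Q(G)=\tTh(n^{1/3})$.
\end{corollary}

\begin{proof}
If $e(C)\ge\alpha|C|^{1/q}$ for all such $C$, then every balanced partition of $V$ has $q$-norm at least $\alpha n^{1/q}$. Partitions into singletons give $s_q(G)\le\Delta n^{1/q}$. Apply Theorem \ref{A}.
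\end{proof}

In the grid $[g]^d$, every set $C$ of at most half of the vertices satisfies $e(C)\ge|C|^{(d-1)/d}$ \cite{BL}. Hence
\begin{equation}\label{gridbounds}
s_2([g]^2)\ge g,\qquad R([g]^2)=\tOm(g),\qquad Q([g]^3)=\tOm(g).
\end{equation}

\begin{theorem}\label{grids}
Every connected graph satisfies
\[
\tOm(\gamma_2(G))\le R(G)\le\tO(\Delta^2\gamma_2(G))\quad\text{and}\quad\tOm(\gamma_3(G))\le Q(G)\le\tO(\Delta^{3/2}\gamma_3(G)).
\]
\end{theorem}

\begin{proof}
Suppose that $[g]^d$ has a model of congestion $c$, with $g/c>1$. Counting incidences gives $g^d\le cn$, so $g\le n$. The lower bounds thus follow from \eqref{gridbounds} and Lemma \ref{mono}.

Conversely, Lemmas \ref{nested} and \ref{embed} give a model of $[2^k]^d$ of congestion $\cO(\Delta^q\log^3n)$, with $k$ as in \eqref{side}. Hence $s_q(G)^{1/(d-1)}=\tO(\Delta^q\gamma_d(G))$, and Proposition \ref{upper} gives the upper bounds.
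\end{proof}

\subsection{Graphs of arbitrary degree.}

\begin{theorem}\label{all}
Every connected graph satisfies $R(G)=\tOm(\tw(G)^{1/2}+\Delta)$ and $Q(G)=\tOm(\tw(G)^{1/3}+\Delta^{1/2})$. Hence $D(G)=\tO(R(G)^2)$ and $D(G)=\tO(Q(G)^3)$, and neither exponent can be lowered.
\end{theorem}

\begin{proof}
The bounds in terms of $\Delta$ are standard. Let $v$ have degree $\Delta$. Take the function $d_G(v,\cdot)$, and possibly change its value at one neighbor of $v$ to $-1$. The unique local minimum is this neighbor if the change was made, and $v$ otherwise. Deciding between the two cases is unstructured search on $\Delta$ items. It requires $\Omega(\Delta)$ randomized or $\Omega(\sqrt\Delta)$ quantum queries.

Chekuri and Chuzhoy \cite{CC} proved that every graph of treewidth $w\geq 2$ has a topological minor of maximum degree at most $3$ and treewidth $\Omega(w/\mathrm{polylog}\,w)$. Let $F$ be a component of largest treewidth of such a minor of $G$. By Lemma \ref{norms},
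\[
s_2(F)^2\ge s_{3/2}(F)^{3/2}\ge s_1(F)=\tOm(\tw(G)).
\]
Theorem \ref{A} gives $R(F)=\tOm(\tw(G)^{1/2})$ and $Q(F)=\tOm(\tw(G)^{1/3})$. Since $F$ has a model of congestion $4$ in $G$, Lemma \ref{mono} transfers these bounds to $G$.

The bounds on $D(G)$ now follow from \eqref{sepalg}. Cubic expanders show that the exponents are optimal: they have $D=\tTh(n)$ by \cite{LTT}, while $R=\tTh(n^{1/2})$ and $Q=\tTh(n^{1/3})$ by Corollary \ref{iso}.
\end{proof}

\begin{corollary}\label{minor}
If $G$ excludes a fixed graph as a minor, then $R(G)=\tTh(\tw(G)+\Delta)$ and $Q(G)=\tTh(\sqrt{\tw(G)+\Delta})$.
\end{corollary}

\begin{proof}
The upper bounds are given by \eqref{sepalg}, and the lower bounds in terms of $\Delta$ by Theorem \ref{all}. By \cite{DeHa}, $G$ has a minor $[g]^2$ with $g=\Omega(\tw(G))$. By \eqref{gridbounds} and Lemma \ref{norms}, this grid has $s_{3/2}\ge s_2\ge g$. Apply Theorem \ref{A} to the grid, and then Lemma \ref{mono}.
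\end{proof}

\begin{corollary}
If $\Delta$ is polylogarithmic, then $\tOm(R(G)^{1/2})\le Q(G)\le\tO(R(G)^{2/3})$.
\end{corollary}

\begin{proof}
By Lemma \ref{norms}, $s_2\le s_{3/2}\le s_2^{4/3}$. Apply Theorem \ref{A}.
\end{proof}

Thus, in bounded degree, quantum algorithms give a polynomial speedup on every family of graphs where $R$ is polynomially large. The two extreme speedups are attained by planar grids and by expanders.

\subsection{$G^p$-unimodal functions.}

\begin{corollary}\label{powers}
Let $\Delta$ and $p$ be fixed. Minimizing a $G^p$-unimodal function on $G$ has randomized query complexity $\tTh(s_2(G))$ and quantum query complexity $\tTh(\sqrt{s_{3/2}(G)})$.
\end{corollary}

\begin{proof}
A function with a unique local minimum in $G$ is $G^p$-unimodal, so Proposition \ref{lower} gives the lower bounds. For the upper bounds, it suffices to find a local minimum in $G^p$. The balls of radius $p$ form a model of $G^p$ in $G$. Both its congestion and the degree of $G^p$ are at most $(\Delta+1)^p$. Apply Lemma \ref{mono} and Proposition \ref{upper}.
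\end{proof}

In particular, suppose that $G$ has bounded degree and that its radius functions are $G^p$-unimodal. Then $\tO(s_2(G))$ evaluations of a radius function suffice to find a center. A randomized method that uses substantially fewer evaluations must exploit some property of radius functions other than their unimodality.

\section{Perspectives}\label{persp}

Some dependence on $\Delta$ in Theorem \ref{A} is unavoidable, since $R(K_n)=\Theta(n)$ and $s_2(K_n)=\Theta(n^{3/2})$. Our proof works with edge cuts because Theorem \ref{racke} does, whereas queries are made at vertices.

\begin{question}
Which parameters determine $R(G)$ and $Q(G)$ up to a factor $n^{o(1)}$ for graphs of arbitrary degree?
\end{question}

The radius functions studied in \cite{CCDDV} are often $p$-weakly peakless, which guarantees a descent to a minimum along a geodesic. Our hard functions descend along paths that may be far from geodesic in $G$, so our lower bounds do not apply under this stronger hypothesis.

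\begin{question}
Which parameter of $G$ determines the number of queries needed to minimize a $p$-weakly peakless function?
\end{question}

Finally, most of our logarithmic losses come from routing. It would be interesting to know whether they can be expressed in terms of $s_q(G)$ instead of $n$, and whether the grids of Theorem \ref{B} can be taken with bounded congestion.

\end{document}
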